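\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\NN}{\mathbb N}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathcal H}
\newcommand{\MM}{\mathcal M}
\newcommand{\EE}{\mathcal E}
\newcommand{\Og}{\Omega}
\newcommand{\al}{\alpha}
\newcommand{\va}{\varepsilon}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title[Marcinkiewicz-type inequalities and optimal meshes]{On Marcinkiewicz-type inequalities on multivariate Lipschitz domains and optimal meshes on compact sets}
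\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Marcinkiewicz type inequalities, sampling discretization, optimal meshes, Lipschitz domains, multivariate polynomials}
\subjclass[2020]{41A17, 41A10, 41A63, 32U15}

\begin{abstract}
We prove Marcinkiewicz type inequalities for polynomials of degree $n$ on every Lipschitz domain in $\RR^d$ and for all $0<p\le\infty$, with $O(n^d)$ sample points taken arbitrarily from the cells of a partition. This answers a question of Dai, Kro\'o and Prymak. The result persists for H\"older domains of exponent $\al>(3^d-1)/(3^d+1)$, but for each $p<\infty$ it fails on some domain bounded by a continuous graph. For $p=\infty$ no regularity is needed: every compact subset of $\RR^d$ or $\CC^d$ has an optimal polynomial mesh.
\end{abstract}

\maketitle

\section{Introduction and main results}

The classical Marcinkiewicz inequality compares the $L^p$ norm of a trigonometric polynomial of degree $n$ with a Riemann sum having $O(n)$ terms. Let $\Pi_n^d$ be the space of real algebraic polynomials of total degree at most $n$ in $d$ variables. For a compact set $\Og\subset\RR^d$, the corresponding problem is to find a partition $\Og=\bigcup_{j=1}^N\Og_j$ such that
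\begin{equation}\label{MZ}
\frac12\sum_{j=1}^N|\Og_j||f(\xi_j)|^p\le\int_\Og|f(\xi)|^p\,d\xi\le2\sum_{j=1}^N|\Og_j||f(\xi_j)|^p
\end{equation}
for all $f\in\Pi_n^d$ and \emph{all} choices of $\xi_j\in\Og_j$. If $|\Og|>0$, then necessarily $N\ge\dim\Pi_n^d\sim n^d$. Dai and Prymak \cite{DP1} attained the order $n^d$ on $C^2$-domains. Dai, Kro\'o and Prymak \cite[Theorem 1.2]{DKP} attained it on $C^\al$-domains with $2-\frac2d<\al\le2$, for $d-1<p<\infty$. For planar $C^1$-domains they obtained $N\le Cn^2\log n$, and they asked whether $N\le Cn^d$ is possible in the remaining range $1\le\al\le2-\frac2d$.

If the points and the weights may both be chosen, then more is known. By recent work of Reis and Rothvoss \cite{RR} and of Dai and Kosov \cite[Corollary 1.2]{DK}, for fixed $0<p\le2$ the $L^p$ norm on any $D$-dimensional space of bounded functions has a weighted discretization with $O(D)$ points. Applied to powers of polynomials, this gives $O(n^d)$ points on every compact set for each fixed $p<\infty$. These points and weights are specially selected and depend on $p$. Such results do not give \eqref{MZ}, as Theorem \ref{thm-neg} below shows, and they do not cover $p=\infty$.

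For $p=\infty$, finite sets $Y_n\subset\Og$ with $\#Y_n\le Cn^d$ and $\|f\|_{C(\Og)}\le C\max_{Y_n}|f|$ for all $f$ of degree at most $n$ are called \emph{optimal meshes}. They are known to exist on convex bodies (Kro\'o \cite{Kr} for $d=2$, Dai and Prymak \cite{DP2} in general), on uniformly perfect subsets of $\RR$ \cite{PV}, and on quasicircles in $\CC$ \cite{PPV}, among other sets. For a general compact set the available bound is $O((n\log n)^d)$, due to Bloom, Bos, Calvi and Levenberg \cite{BBCL}; see the discussion in \cite{PPV}.

To state our results, put $\osc(f;A):=\sup_{\xi,\xi'\in A}|f(\xi)-f(\xi')|$. Partitions consist of Borel sets. For $p=\infty$, norms are suprema and $(\sum_j|\Og_j||a_j|^p)^{1/p}$ means $\max_j|a_j|$. We write $C,c$ for positive constants that may differ at each occurrence, and $a\sim b$ if $cb\le a\le Cb$. The H\"older classes $C^{0,\al}$ of domains are described in Definition \ref{def-dom}. The class $C^{0,1}$ of Lipschitz domains contains all convex bodies and all $C^\al$-domains of \cite{DKP}, $1\le\al\le2$. Set
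\[
\al_d:=\frac{3^d-1}{3^d+1}<1 .
\]

\begin{thm}\label{thm-main}
Let $d\ge2$, $\al_d<\al\le1$ and $p_0>0$, and let $\Og\subset\RR^d$ be a compact $C^{0,\al}$-domain. For every $n\in\NN$ and $0<\va<1$ there is a partition $\Og=\bigcup_{j=1}^N\Og_j$ with $N\le C(\Og,p_0)(n/\va)^d$ such that, for all $f\in\Pi_n^d$ and all $p_0\le p\le\infty$,
\begin{equation}\label{main}
\Bigl(\sum_{j=1}^N|\Og_j|\osc(f;\Og_j)^p\Bigr)^{1/p}\le\va\|f\|_{L^p(\Og)}.
\end{equation}
\end{thm}

\begin{cor}\label{cor-main}
Let $\Og$ be as in Theorem \ref{thm-main}, for instance any Lipschitz domain. For every $0<p<\infty$ and $n\in\NN$, \eqref{MZ} holds for a partition with $N\le C(\Og,p)n^d$. Moreover, for $0<\va<1$ a single partition with $N\le C(\Og)(n/\va)^d$ satisfies
\[
(1-\va)\|f\|_{L^p(\Og)}\le\Bigl(\sum_{j=1}^N|\Og_j||f(\xi_j)|^p\Bigr)^{1/p}\le(1+\va)\|f\|_{L^p(\Og)}
\]
for all $1\le p\le\infty$, $f\in\Pi_n^d$ and $\xi_j\in\Og_j$.
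\end{cor}

This answers the question of \cite{DKP} affirmatively in every dimension and removes the restriction on $p$. The proof does not use tangential Bernstein inequalities. Our cells are sets on which a normalized reproducing kernel is almost constant; unlike the cells in \cite{DKP}, they are not explicit and need not be connected. In Section 2 we count such cells by a volume argument. In Section 3 we show that few of them lie near the boundary of a graph domain (a domain of special type). Section 4 contains the choice of the kernels and the proof of \eqref{main} for these domains, and Section 5 treats general domains.

In Section 6 we check that the order $(n/\va)^d$ in Theorem \ref{thm-main} is best possible, and we show that some regularity of the boundary is necessary.

\begin{thm}\label{thm-neg}
Let $d\ge2$ and $0<p<\infty$. There are a continuous function $g:[-1,1]\to[1,2]$, integers $n_k\to\infty$ and $c>0$ with the following property. If a partition of
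\[
\Og=\{\xi\in[-1,1]^{d-1}\times\RR:\ 0\le\xi_d\le g(\xi_1)\}
\]
satisfies $\sum_{j=1}^N|\Og_j||f(\xi_j)|^p\le C_0\int_\Og|f|^p$ for all $f\in\Pi^d_{n_k}$ and all $\xi_j\in\Og_j$, then $N\ge c\,2^kn_k^d/C_0$.
\end{thm}

For $p=\infty$ there is no such obstruction. In Section 7 we apply the results of Section 2 to prove the following.

\begin{thm}\label{thm-mesh}
Let $d\ge1$, $n\in\NN$, $0<\va<1$, and let $\Og\subset\CC^d$ be any compact set. There is a partition of $\Og$ into $N\le C_d\,n^d\va^{-2d}$ sets $\Og_j$ such that
\[
\max_j\osc(f;\Og_j)\le\va\|f\|_{C(\Og)}
\]
for every complex polynomial $f$ of degree at most $n$. If $\Og\subset\RR^d$, one can take $N\le C_d(n/\va)^d$. In particular, $(1-\va)\|f\|_{C(\Og)}\le\max_j|f(\xi_j)|$ for any $\xi_j\in\Og_j$, so every compact set has an optimal mesh, with constants depending only on $d$.
\end{thm}

\section{Covering numbers for reproducing kernels}

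In this section we bound the number of separated points in the metric defined by a reproducing kernel. The bound is the same for all inner products.

Put $dd^c=\frac i\pi\partial\bar\partial$, $\beta=dd^c|z|^2$ and $\ell(z)=\frac12\log(1+|z|^2)$. Let $\HH$ be the class of plurisubharmonic functions $u$ on $\CC^d$ for which $u-\ell$ extends smoothly to the projective space $\PP^d$. By Stokes' theorem, $dd^cu_1\wedge\dots\wedge dd^cu_d$ is a probability measure whenever $u_1,\dots,u_d\in\HH$.

A \emph{system of degree $M$} is a tuple $\Phi=(p_1,\dots,p_D)$ spanning the complex polynomials of degree at most $M$. It is \emph{real} if all $p_i\in\Pi_M^d$. Homogenizing $\Phi$ gives an embedding $[\Phi]:\PP^d\to\PP^{D-1}$, and $\frac1M\log|\Phi|\in\HH$. For a unit vector $Z\in\CC^D$ let $P_Z=ZZ^*$. With the Hilbert--Schmidt norm,
\[
\varrho([Z],[Z']):=\bigl(1-|\langle Z,Z'\rangle|^2\bigr)^{1/2}=2^{-1/2}\|P_Z-P_{Z'}\|
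\]
is a metric on $\PP^{D-1}$. We denote its pullback by $[\Phi]$ to $\CC^d$ by $\varrho_\Phi$, or simply by $\varrho$.

Suppose that $\Phi$ is an orthonormal basis for some inner product. Then $K(z):=|\Phi(z)|^2=\max_{F\ne0}|F(z)|^2/\|F\|^2$ is the diagonal of the reproducing kernel. If $F(z')=0$, then the conjugate coefficient vector of $F$ is orthogonal to $\Phi(z')$, and hence
\begin{equation}\label{vanish}
|F(z)|\le\varrho(z,z')\sqrt{K(z)}\,\|F\|.
\end{equation}

\begin{prop}\label{prop-cover}
Let $\Phi$ be a system of degree $M\ge1$ and $0<\rho\le\frac12$. Suppose that $z_1,\dots,z_N\in\CC^d$ have mutual $\varrho$-distances at least $\rho$, and put $B_i=\{z:\varrho(z,z_i)<\rho/2\}$.
\begin{enumerate}[\rm (i)]
\item We have $N\le C_dM^d\rho^{-2d}$.
\item If $\Phi$ and the points $z_i$ are real, then there is $u\in\HH$ with $\bigl|Mu-\log|\Phi|\bigr|\le1$ and
\[
N\le C_d(M/\rho)^d\int_{\bigcup_iB_i}(dd^cu)^d\le C_d(M/\rho)^d .
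\]
\end{enumerate}
\end{prop}

We use Lelong's inequality \cite[\S15]{Ch}: a closed $d$-dimensional complex submanifold of a ball of radius $r$ in $\CC^m$ that passes through the center has volume at least that of a ball of radius $r$ in $\CC^d$. The idea of counting separated points in this way is taken from Gromov \cite{Gr}.

\begin{proof}
Let $\omega=dd^c\log|Z|$ be the Fubini--Study form on $\PP^{D-1}$. In a standard affine chart centered at $[\Phi(z_i)]$ we have $\varrho(\zeta,0)\le|\zeta|$, and $\omega\ge\frac18dd^c|\zeta|^2$ for $|\zeta|\le1$. Lelong's inequality therefore gives
\begin{equation}\label{lelong}
\int_{B_i}[\Phi]^*\omega^d\ge c_d\rho^{2d}.
\end{equation}
The sets $B_i$ are disjoint and $[\Phi]^*\omega^d$ has total mass $M^d$. This proves (i).

For (ii), let $Y=\im P_Z$, taken entrywise, and $\Theta=(\rho^2+\|Y\|^2)^{1/2}$. Then $\Theta$ is a smooth function on $\PP^{D-1}$, and $\|Y\|^2=\frac12(1-|Z^TZ|^2)$, so $0<\Theta\le1$. Take a unit vector $W\perp Z$ and differentiate along the line $\zeta\mapsto[Z+\zeta W]$ at $\zeta=0$. We get $\partial_\zeta P=WZ^*$ and $\partial_\zeta\partial_{\bar\zeta}P=WW^*-ZZ^*$. Since $Y=(P-P^T)/(2i)$, it follows that
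\[
\|\partial_\zeta Y\|^2=\tfrac12\bigl(1-|W^TZ|^2\bigr)\ge\tfrac12|Z^TZ|^2,\qquad \|\partial_\zeta\partial_{\bar\zeta}Y\|\le\sqrt2 ,
\]
where we applied Bessel's inequality to $\bar Z$ and the orthonormal pair $Z,W$. As a function of $Y$, $\Theta$ has gradient of norm at most $1$ and Hessian at least $\rho^2\Theta^{-3}I$. Hence, at $\zeta=0$,
\[
\partial_\zeta\partial_{\bar\zeta}\Bigl(\log|Z+\zeta W|+\frac\Theta4\Bigr)\ge\frac12-\frac{\sqrt2}4+\frac{\rho^2}{8\Theta^3}|Z^TZ|^2>0 .
\]
Thus $u:=\frac1M(\log|\Phi|+\frac14\Theta\circ[\Phi])\in\HH$. At real points $Y=0$, so on $B_i$ we have $\|Y\|\le\rho/\sqrt2$. There $\Theta\le2\rho$ and $|Z^TZ|^2\ge\frac34$, and so $dd^cu\ge c(M\rho)^{-1}[\Phi]^*\omega$ with an absolute constant $c$. By \eqref{lelong}, $\int_{B_i}(dd^cu)^d\ge c_d(\rho/M)^d$, and (ii) follows.
\end{proof}

\section{Covering numbers near the boundary of a domain of special type}

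Throughout this section and the next, $d\ge2$, $\al_d<\al\le1$, and $g:\RR^{d-1}\to[2,L]$ satisfies $|g(x)-g(x')|\le L|x-x'|^\al$. Define
\begin{align*}
G&:=\{(x,y):\ x\in[-1,1]^{d-1},\ 1\le y\le g(x)\},\\
G_*&:=\{(x,y):\ x\in[-2,2]^{d-1},\ 0\le y\le g(x)\},
\end{align*}
and $\Gamma:=\{(x,g(x)):x\in[-1,1]^{d-1}\}$. We write $\|F\|_*=\|F\|_{L^2(G_*)}$. Constants depend on $g$ only through $\al$ and $L$.

Let $a_0=\al$ and $a_k=(a_{k-1}+\al-1)/3$. This sequence decreases, and
\[
2a_d=3^{-d}(1+\al)-(1-\al).
\]
Thus $\al>\al_d$ means precisely that $a_d>0$. Put $\gamma=a_d/4$.

\begin{thm}\label{thm-layer}
Let $\kappa\ge1$, $n\le M\le\kappa n$ and $n^{-2}/\kappa\le t\le\frac12$. Suppose that an inner product on $\Pi_M^d$ satisfies
\begin{equation}\label{compare}
t^\kappa\|F\|_*^2\le\|F\|^2\le\kappa\|F\|_*^2,\qquad F\in\Pi_M^d,
\end{equation}
and let $\varrho$ be the associated metric. Then, for $0<\rho\le1$, every subset of $\{\xi\in\RR^d:\dist(\xi,\Gamma)\le\kappa t\}$ can be split into at most $C(n/\rho)^dt^\gamma$ sets of $\varrho$-diameter at most $\rho$. Here $C=C(d,\al,L,\kappa)$.
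\end{thm}

For the proof we need an estimate of Monge--Amp\`ere masses near $\Gamma$. Let
\[
\Gamma_r=\{z\in\CC^d:\dist(z,\Gamma)<r\},\qquad\phi_s(z',z_d)=(z',e^sz_d),\qquad u^s=u\circ\phi_s .
\]
The map $\phi_s$ is an automorphism of $\PP^d$, so $u^s\in\HH$ if $u\in\HH$. Let $\mathcal U_r$ be the set of $u\in\HH$ such that $u^s\ge u-r$ for all $0\le s\le1$. It is convex and invariant under the maps $u\mapsto u^s$.

\begin{lem}\label{lem-MA}
If $r>0$ and $u\in\mathcal U_r$, then $\int_{\Gamma_r}(dd^cu)^d\le Cr^{a_d}$.
\end{lem}

\begin{proof}
We may assume $r\le1$. We show by induction on $k=0,\dots,d$ that
\[
m_k(r):=\sup_{u\in\mathcal U_r}r^{k-d}\int_{\Gamma_r}(dd^cu)^k\wedge\beta^{d-k}\le Cr^{a_k}.
\]
For $k=0$ this holds because $\Gamma_r$ has volume at most $Cr^{d+\al}$. Let $k\ge1$ and $u\in\mathcal U_r$. Since $\beta\le Cdd^c\ell$ on $\Gamma_1$, it suffices to consider small $r$.

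Fix a smooth compactly supported function $\vartheta\ge0$ equal to $1$ on a ball containing $\phi_s(\Gamma_2)$ for all $0\le s\le1$, and put
\[
w=\ell+c_0\vartheta\,(r^2+|\im z|^2)^{1/2}.
\]
The square root is convex and $1$-Lipschitz, so $w\in\HH$ for a small $c_0>0$ independent of $r$. Moreover, for $0\le s\le1$,
\begin{equation}\label{w}
|w^s-w|\le Cs\ \text{ on }\CC^d,\qquad dd^cw\sim r^{-1}\beta\ \text{ on }\phi_s(\Gamma_{2r}).
\end{equation}
Consider the probability measures $T_s=(dd^cu^s)^k\wedge(dd^cw)^{d-k}$. Choose a smooth $\chi$ supported in $\Gamma_{2r}$ with $0\le\chi\le1$, $\chi=1$ on $\Gamma_r$ and $|\nabla\chi|\le C/r$. By \eqref{w}, it suffices to show that $\int\chi\,T_0\le Cr^{a_k}$.

First we find $s$ for which $\int\chi\,T_s$ is small. By \eqref{w} and a change of variables, $\int\chi\,T_s\le C\,T_0(\phi_s(\Gamma_{2r}))$. If $z\in\phi_s(\Gamma_{2r})$, then $|e^{-s}\re z_d-g(\re z')|\le Cr^\al$. As $g\ge2$, this confines $s$ to an interval of length $Cr^\al$. Put $\sigma=r^{\al-a_k}\in[r,1]$. Averaging over $[0,\sigma]$, we find $s\in[0,\sigma]$ with
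\begin{equation}\label{shift}
\int\chi\,T_s\le Cr^\al/\sigma=Cr^{a_k}.
\end{equation}

Next we estimate $v:=u^s-u\ge-r$ by means of the mixed Monge--Amp\`ere energy (cf.\ \cite{BB})
\[
\EE(u_0,\dots,u_d)=\sum_{i=0}^d\int(u_i-\ell)\,dd^cu_0\wedge\dots\wedge dd^cu_{i-1}\wedge(dd^c\ell)^{d-i},\qquad u_i\in\HH .
\]
By Stokes' theorem, $\EE$ does not change when two adjacent arguments are interchanged, so it is symmetric. Hence replacing $u_i$ by $u_i'$ changes $\EE$ by $\int(u_i'-u_i)\bigwedge_{j\ne i}dd^cu_j$. This integral is unchanged if all functions are composed with $\phi_s$. Therefore $\EE(u_0^s,\dots,u_d^s)-\EE(u_0,\dots,u_d)$ does not depend on $u_0,\dots,u_d$. Taking all $u_i=\ell$ and using $0\le\ell^s-\ell\le s$, we see that it is at most $(d+1)s$. Now take $k+1$ arguments equal to $u$ and $d-k$ equal to $w$. By \eqref{w}, replacing $w^s$ by $w$ changes $\EE$ by at most $Cs$. Thus
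\[
\sum_{i=0}^k\int v\,(dd^cu^s)^i\wedge(dd^cu)^{k-i}\wedge(dd^cw)^{d-k}\le Cs .
\]
Each term is at least $-r$, so $\int(v+r)T_0\le C\sigma$.

Finally, write $T_s-T_0=dd^cv\wedge S$, where
\[
S=\sum_{i=0}^{k-1}(dd^cu^s)^i\wedge(dd^cu)^{k-1-i}\wedge(dd^cw)^{d-k}\le C(dd^c\bar u)^{k-1}\wedge(dd^cw)^{d-k}
\]
and $\bar u=\frac12(u+u^s)\in\mathcal U_{2r}$. By Stokes' theorem and $v+r\ge0$,
\[
\int dv\wedge d^cv\wedge S=\int(v+r)(T_0-T_s)\le C\sigma .
\]
By \eqref{w} and the induction hypothesis,
\[
\int d\chi\wedge d^c\chi\wedge S\le Cr^{-2}\int_{\Gamma_{2r}}\beta\wedge S\le Cr^{-1}m_{k-1}(2r)\le Cr^{a_{k-1}-1}.
\]
Integrating by parts and using the Cauchy--Schwarz inequality, we obtain
\[
\Bigl|\int\chi\,(T_s-T_0)\Bigr|=\Bigl|\int d\chi\wedge d^cv\wedge S\Bigr|\le C\bigl(\sigma r^{a_{k-1}-1}\bigr)^{1/2}=Cr^{a_k}.
\]
Together with \eqref{shift}, this completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-layer}]
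It suffices to bound the number $N$ of points $\xi_i$ of the given set with mutual $\varrho$-distances at least $\rho/2$. For bounded $n$ the number $t$ is bounded below and Proposition \ref{prop-cover}(ii) suffices, so let $n$ be large.

Let $\Phi$ be a real orthonormal basis, and let $\Phi'$ be the system of weighted monomials with $\langle\Phi'(z),\Phi'(\zeta)\rangle=(1+z\cdot\bar\zeta)^M$. Then $\Psi=\Phi\otimes\Phi'$ is a real system of degree $2M$, and $1-\varrho_\Psi^2=(1-\varrho_\Phi^2)(1-\varrho_{\Phi'}^2)$. So the points $\xi_i$ are $\rho/2$-separated for $\varrho_\Psi$. Let $u$ and $B_i$ be given by Proposition \ref{prop-cover}(ii) for $\Psi$. For $z\in B_i$ we have $\varrho_{\Phi'}(z,\xi_i)<\frac14$, whence
\[
\frac{|z-\xi_i|^2}{(1+|z|^2)(1+|\xi_i|^2)}\le1-\frac{|1+z\cdot\xi_i|^2}{(1+|z|^2)(1+|\xi_i|^2)}\le\frac1M .
\]
Consequently $|z-\xi_i|\le Cn^{-1/2}$.

Let $0\le s\le1$. Since $\phi_{-s}(G_*)\subset G_*$, we have $\|F\circ\phi_{-s}\|_*^2\le e\|F\|_*^2$. By \eqref{compare} and the extremal property of $|\Phi|^2$, this gives $|\Phi\circ\phi_s|^2\ge ct^\kappa|\Phi|^2$. Also $|\Phi'\circ\phi_s|\ge|\Phi'|$. Hence $u^s\ge u-Cn^{-1}\log n$.

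Thus $u\in\mathcal U_r$ and $\bigcup_iB_i\subset\Gamma_r$ with $r=C(t+n^{-1/2})\le Ct^{1/4}$. Lemma \ref{lem-MA} now yields $N\le C(n/\rho)^dt^\gamma$.
\end{proof}

\section{Marcinkiewicz type inequalities on domains of special type}

We keep the notation of Section 3, fix an integer $k\ge2$, and put $q=2/k$. Constants in this section may depend on $d,\al,L,k$, but not on $n$, $\va$ or $p\in[q,\infty]$.

\begin{thm}\label{thm-special}
For $n\in\NN$ and $0<\va<1$ there is a partition $G=\bigcup_{j=1}^NG_j$ with $N\le C(n/\va)^d$ such that, for all $f\in\Pi_n^d$ and $q\le p\le\infty$,
\[
\Bigl(\sum_{j=1}^N|G_j|\osc(f;G_j)^p\Bigr)^{1/p}\le C\va\|f\|_{L^p(G_*)}.
\]
\end{thm}

Besides Bernstein's inequality, we use the classical Remez and Nikolskii inequalities (see \cite{BE}). If $P\in\Pi_M^1$, $a\ge1$, $q\le p\le\infty$, and $I$ is an interval with midpoint $x_0$, then
\begin{gather}
\|P\|_{L^p[0,a+M^{-2}]}\le C_q\|P\|_{L^p[0,a]},\label{remez}\\
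|P(x_0)|^q\le\frac{C_qM}{|I|}\int_I|P|^q,\qquad\|P\|_{C(I)}^q\le\frac{C_qM^2}{|I|}\int_I|P|^q.\label{nik}
\end{gather}
We also need Jackson type kernels. Given $b\in\NN$ and $R\ge4$, let $\nu=\lfloor n/(2bd)\rfloor$ and
\[
V_\xi(\zeta)=\prod_{i=1}^d\Bigl(\frac{\sin((2\nu+1)\arcsin v_i)}{(2\nu+1)v_i}\Bigr)^b,\qquad v_i=\frac{\zeta_i-\xi_i}R .
\]
Then $V_\xi\in\Pi_n^d$, $V_\xi(\xi)=1$, $\nabla V_\xi(\xi)=0$, and
\begin{equation}\label{jackson}
|V_\xi(\zeta)|\le\min\bigl\{1,\ C(1+n|\xi-\zeta|)^{-b}\bigr\},\qquad|\xi-\zeta|\le R .
\end{equation}
Also $V_\xi(\zeta)\ge c$ if $\max_i|\xi_i-\zeta_i|\le1/n$. We always take $R$ larger than the diameter of the domain. Finally, define the local averages
\[
\MM F(\xi)=\Bigl(n^d\int_{G_*}\frac{|F(\zeta)|^q\,d\zeta}{(1+n|\xi-\zeta|)^{d+1}}\Bigr)^{1/q}.
\]
Clearly $\MM F(\xi)\sim\MM F(\xi')$ if $|\xi-\xi'|\le C/n$. Young's inequality gives $\|\MM F\|_{L^p(\RR^d)}\le C\|F\|_{L^p(G_*)}$ for $p\ge q$, and H\"older's inequality gives $\MM F\le Cn^{d/2}\|F\|_*$.

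\begin{lem}\label{lem-local}
There is $A_0=A_0(d,\al,k)\ge1$ with the following property. If $\kappa\ge1$, $F\in\Pi_{\kappa n}^d$, and $G_*$ contains the ball with center $\xi$ and radius $r\le1$, then for $\zeta\in G_*$
\[
|F(\zeta)|\le C_\kappa r^{-A_0}(1+n|\xi-\zeta|)^{A_0}\MM F(\xi),\qquad|\nabla F(\xi)|\le C_\kappa nr^{-A_0}\MM F(\xi).
\]
\end{lem}

\begin{proof}
By \eqref{remez} in the variable $y$, the maximum of $|F|$ on $G_*$ is at most a constant times its maximum over the points of $G_*$ with $y\le g(x)-(\kappa n)^{-2}$. Each such point lies in a cube of side $cn^{-2/\al}$ contained in $G_*$. So \eqref{nik}, applied in each variable, gives $\|F\|^q_{C(G_*)}\le Cn^a\int_{G_*}|F|^q$ with $a=2d+2d/\al$. We deduce that
\[
|F(\zeta)|^q\le Cn^dr^{-a}(1+n|\xi-\zeta|)^a\int_{G_*}|F|^q,\qquad\zeta\in G_* .
\]
Indeed, if $|\xi-\zeta|>r/2$, then $n\le2r^{-1}n|\xi-\zeta|$. Otherwise we use the first inequality in \eqref{nik} on a cube of side $cr$ centered at $\zeta$.

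Apply this estimate to $FV_\zeta$ with $bq\ge d+1$, and use $1+n|\xi-\zeta'|\le(1+n|\xi-\zeta|)(1+n|\zeta-\zeta'|)$ under the integral. This gives the first assertion with the exponent $A'=(a+d+1)/q$. Taking now $b\ge A'$, we get $\|FV_\xi\|_{C(G_*)}\le Cr^{-A'}\MM F(\xi)$. Since $\nabla F(\xi)=\nabla(FV_\xi)(\xi)$, Bernstein's inequality on the diameters of the ball gives the second assertion with $A_0=A'+1$.
\end{proof}

We now fix the parameters. Choose an integer $A\ge A_0/\al$, and put
\begin{gather*}
A_1=d(A+1)+1,\qquad\eta=\frac\gamma{7kd+5},\qquad J=\Bigl\lceil\frac{A_1+1}\eta\Bigr\rceil,\\
m_j=(k+2)^jn,\quad0\le j\le J .
\end{gather*}
From now on $b=(k+1)A+d$ in the definition of $V_\xi$.

For $n^{-2}/(2L)\le t\le\frac12$ consider the layer
\[
G(t)=\{(x,y)\in G:\ Lt\le g(x)-y<2Lt\}.
\]
Divide $\RR^d$ into half-open cubes of side $h=c_0\va t^{A+1}/n$. Let $X$ be the set of centers of the cubes that meet $G(t)$. From here on, $x,x',y$ denote points of $X$, and $I_x$ is the cube with center $x$. Put $\mu=h^d\sum_{x\in X}\delta_x$. If $c_0$ is small, every point of every $I_x$ is the center of a ball of radius $ct^{1/\al}$ contained in $G_*$. So Lemma \ref{lem-local} gives, for $F\in\Pi^d_{m_J}$, $x\in X$ and $\zeta\in G_*$,
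\begin{gather}
|F(\zeta)|\le Ct^{-A}(1+n|x-\zeta|)^A\MM F(x),\label{peetre}\\
\osc(F;I_x)\le C\va t\,\MM F(x).\label{fine}
\end{gather}
Comparing sums with integrals over the cubes $I_x$ and using \eqref{fine}, we also get
\begin{equation}\label{upper}
\|F\|_{L^p(\mu)}+\|\MM F\|_{L^p(\mu)}\le C\|F\|_{L^p(G_*)},\qquad q\le p\le\infty .
\end{equation}
No constant here or below depends on $t$.

The next lemma is the main step. It selects a part of a given set $E$ on which the reproducing kernels of two different degrees are almost constant on the diagonal and almost equal there. The losses are only small powers of $t$.

\begin{lem}\label{lem-select}
Let $E\subset X$ and $\mu(E)\ge t^{A_1}$. Then there are a set $E'\subset E$ with $\mu(E')\ge ct^{3\eta}\mu(E)$, an inner product on some $\Pi_M^d$, $n\le M\le m_J$, satisfying \eqref{compare} with $\kappa\le C$, and functions $H_f$ on $E'$, $f\in\Pi_n^d$, such that for $x,x'\in E'$ and $q\le p\le\infty$
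\begin{gather}
|f(x)|\le H_f(x),\qquad|f(x)-f(x')|\le\varrho(x,x')\bigl(H_f(x)+|f(x')|H_1(x)\bigr),\label{H1}\\
\|H_f\|_{L^p(E',\mu)}\le Ct^{-2k\eta}\|f\|_{L^p(G_*)}.\label{H2}
\end{gather}
Here $\varrho$ is the metric of the inner product, and $H_1$ corresponds to $f\equiv1$.
\end{lem}

\begin{proof}
Put $\tau_0=1$ and $\tau_{j+1}=\tau_j^k\,t^{A_1+2+2(k+1)A+2k}$. For $S\subset X$ and $0\le j\le J$, equip $\Pi^d_{m_j}$ with the norm
\[
\|F\|_{j,S}^2=\int_SF^2\,d\mu+\tau_j\|F\|_*^2 .
\]
By \eqref{upper}, these norms satisfy \eqref{compare} with $\kappa\le C$. Let $s_i$ be the eigenvalues of the form $\int_SF^2d\mu$ on $\Pi_{m_j}^d$ relative to $\|F\|_*^2$, and put
\[
D_j(S)=\sum_i\log(1+s_i/\tau_j).
\]
Up to an additive constant independent of $S$, this is the logarithm of the Gram determinant of $\|\cdot\|_{j,S}$. By \eqref{upper}, $0\le s_i\le C$. Moreover,
\[
\sum_is_i=\int_S\max_{F\ne0}\frac{F(x)^2}{\|F\|_*^2}\,d\mu(x)\ge\int_S\frac{d\mu(x)}{\|V_x\|_*^2}\ge cn^d\mu(S).
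\]
Hence
\begin{equation}\label{D}
cn^d\mu(S)\le D_j(S)\le Cn^d\log(1/t)\le Cn^d/t .
\end{equation}

We first choose $j$ and $S$. Let $\Delta_j$ be the minimum of $D_j(S)\mu(S)^{-J-1}$ over all nonempty $S\subset E$. By \eqref{D},
\begin{equation}\label{Delta}
cn^d\mu(E)^{-J}\le\Delta_j\le Cn^dt^{-1}\mu(E)^{-J-1}\le Cn^dt^{-J\eta}\mu(E)^{-J}.
\end{equation}
So $\Delta_{j+1}\le Ct^{-\eta}\Delta_j$ for some $j<J$. Fix this $j$ and a set $S$ attaining $\Delta_{j+1}$. Since $\Delta_{j+1}\ge cn^d\mu(S)^{-J}$ and $D_j(S)\ge\Delta_j\mu(S)^{J+1}$, we have
\begin{equation}\label{S}
\mu(S)\ge ct^\eta\mu(E),\qquad D_j(S)\ge ct^\eta D_{j+1}(S).
\end{equation}
Put $\lambda=(J+1)D_{j+1}(S)/\mu(S)$. By \eqref{D} and \eqref{S},
\begin{equation}\label{lambda}
cn^d\le\lambda\le Cn^dt^{-A_1-2}.
\end{equation}

Let $K_j(\cdot,\cdot)$ and $K_{j+1}(\cdot,\cdot)$ be the reproducing kernels of $\|\cdot\|_{j,S}$ and $\|\cdot\|_{j+1,S}$. Removing a point $x$ from $S$ multiplies the second Gram determinant by $1-h^dK_{j+1}(x,x)$. On the other hand, minimality gives $D_{j+1}(S\setminus\{x\})\ge(1-1/\#S)^{J+1}D_{j+1}(S)$, also when $\#S=1$. Therefore
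\[
h^dK_{j+1}(x,x)\le D_{j+1}(S)-D_{j+1}(S\setminus\{x\})\le\frac{J+1}{\#S}D_{j+1}(S)=h^d\lambda .
\]
Since $\tau_{j+1}\le\tau_j$ and $m_j\le m_{j+1}$, we conclude that
\begin{equation}\label{Kup}
K_j(x,x)\le K_{j+1}(x,x)\le\lambda,\qquad x\in S .
\end{equation}
Next, the inequality $\frac s{1+s}\ge\frac{\log(1+s)}{1+\log(1+s)}$, $s\ge0$, and \eqref{S} give
\[
\int_SK_j(x,x)\,d\mu(x)=\sum_i\frac{s_i/\tau_j}{1+s_i/\tau_j}\ge\frac{cD_j(S)}{\log(1/t)}\ge2c_1t^{2\eta}\lambda\mu(S)
\]
for some $c_1>0$. Let $E'=\{x\in S:K_j(x,x)\ge c_1t^{2\eta}\lambda\}$. By \eqref{Kup} and \eqref{S}, $\mu(E')\ge c_1t^{2\eta}\mu(S)\ge ct^{3\eta}\mu(E)$.

We take $M=m_{j+1}$ and the inner product of $\|\cdot\|_{j+1,S}$. For $x\in E'$ define
\[
Q_x=\frac{K_j(x,\cdot)}{K_j(x,x)},\qquad H_f(x)=\sqrt\lambda\,\|fQ_x^kV_x\|_{j+1,S}.
\]
The polynomial $fQ_x^kV_x$ has degree at most $km_j+2n\le M$ and equals $f(x)$ at $x$. So \eqref{Kup} gives the first inequality in \eqref{H1}. The second follows from \eqref{Kup} and \eqref{vanish} applied to $(f-f(x'))Q_x^kV_x$.

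It remains to prove \eqref{H2}. By the reproducing property, for $x\in E'$ and $y\in S$,
\begin{equation}\label{schur}
\begin{split}
&\|Q_x\|_{j,S}^2=K_j(x,x)^{-1}\le Ct^{-2\eta}/\lambda,\\
&\int_{E'}Q_x(y)^2\,d\mu(x)\le Ct^{-4\eta}\lambda^{-2}K_j(y,y)\le Ct^{-4\eta}/\lambda .
\end{split}
\end{equation}
In particular, $\MM Q_x(x)\le Cn^{d/2}\|Q_x\|_*\le Ct^{-1}\tau_j^{-1/2}$ by \eqref{lambda}. Let $F=fQ_x^kV_x$. Applying \eqref{peetre} to $f$ and to $Q_x$, and using \eqref{jackson}, we get
\[
|F(\zeta)|\le Ct^{-(k+1)A-k}\tau_j^{-k/2}(1+n|x-\zeta|)^{-d}\MM f(x),\qquad\zeta\in G_* .
\]
By \eqref{lambda} and the choice of $\tau_{j+1}$, it follows that $\lambda\tau_{j+1}\|F\|_*^2\le C\MM f(x)^2$. On $S$ we have $|F|\le H_f(x)$ by \eqref{Kup}, and $|F|^q\le|f|^qQ_x^2$ because $kq=2$. Therefore
\[
H_f(x)^2\le H_f(x)^{2-q}\int_S\lambda Q_x^2|f|^q\,d\mu+C\MM f(x)^2 .
\]
One of the two terms on the right is at least $H_f(x)^2/2$, so
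\[
H_f(x)^q\le2\int_S\lambda Q_x(y)^2|f(y)|^q\,d\mu(y)+C\MM f(x)^q .
\]
By \eqref{schur} and Schur's test, the operator with kernel $\lambda Q_x(y)^2$ maps $L^{p/q}(S,\mu)$ to $L^{p/q}(E',\mu)$ with norm at most $Ct^{-4\eta}$. Since $4/q=2k$, \eqref{H2} now follows from \eqref{upper}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-special}]
By \eqref{remez}, replacing $g$ by $g+n^{-2}$ increases $\|f\|_{L^p(G_*)}$ by at most a constant factor. So it is enough to partition the part of $G$ lying at least $n^{-2}$ below the graph. This part is covered by the disjoint layers $G(t)$ with $t=2^{-i}\ge n^{-2}/(2L)$, $i\in\NN$. Fix one such $t$.

Apply Lemma \ref{lem-select} to $E=X$, remove $E'$ from $E$, and repeat while $\mu(E)\ge t^{A_1}$. Since $\mu(X)\le|G_*|$, the process stops after at most $Ct^{-3\eta}\log(1/t)\le Ct^{-4\eta}$ steps. At most $t^{A_1}h^{-d}\le C(n/\va)^dt$ points remain, and each of them will form a group by itself. Put $\rho=c_2\va t^{7k\eta}$ with a small constant $c_2$. By Theorem \ref{thm-layer}, each removed set $E'$ splits into at most $C(n/\rho)^dt^\gamma$ groups of diameter at most $\rho$ in its own metric $\varrho$. The total number of groups is at most
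\begin{equation}\label{count}
C(n/\va)^d\bigl(t^{\gamma-(7kd+4)\eta}+t\bigr)\le C(n/\va)^dt^\eta .
\end{equation}

Let $x,x'$ belong to one group $Y\subset E'$. By \eqref{H2}, $H_1\le Ct^{-2k\eta}$, so $\rho H_1\le\frac12$ if $c_2$ is small. Substituting $|f(x')|\le H_f(x)+|f(x)-f(x')|$ in \eqref{H1}, we obtain
\begin{equation}\label{group}
|f(x)-f(x')|\le C\rho t^{-2k\eta}H_f(x).
\end{equation}
For $f=V_x$, \eqref{group} and \eqref{H2} with $p=\infty$ give $|1-V_x(x')|\le C\rho t^{-4k\eta}\le\frac12$, again for small $c_2$. Hence $|x-x'|\le C/n$ by \eqref{jackson}. In particular, $\MM f(x)\sim\MM f(x')$ for every $f\in\Pi_n^d$.

To each group $Y$ we assign the cell $G_Y=G(t)\cap\bigcup_{x\in Y}I_x$. These cells partition $G(t)$, and $|G_Y|\le\mu(Y)$. By \eqref{fine} and \eqref{group}, for every $x\in Y$,
\[
\osc(f;G_Y)\le C\rho t^{-2k\eta}H_f(x)+C\va t\,\MM f(x).
\]
The first term is omitted for the remaining single points. Now use \eqref{H2} for each of the at most $Ct^{-4\eta}$ sets $E'$, together with \eqref{upper}. Since $1/p\le k/2$, we get
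\[
\Bigl(\sum_Y|G_Y|\osc(f;G_Y)^p\Bigr)^{1/p}\le C\bigl(\rho t^{-6k\eta}+\va t\bigr)\|f\|_{L^p(G_*)}\le C\va t^\eta\|f\|_{L^p(G_*)}.
\]
Both $\sum_tt^\eta$ and $(\sum_tt^{\eta p})^{1/p}\le(\sum_tt^{\eta q})^{1/q}$ are bounded. Summing this estimate and \eqref{count} over the layers proves the theorem.
\end{proof}

\section{Marcinkiewicz type inequalities on general domains}

We pass to general domains by a covering argument, as in \cite{DP1,DKP}.

\begin{defn}\label{def-dom}
Let $0<\al\le1$. The closure $\Og$ of a bounded open subset of $\RR^d$ is a \emph{compact $C^{0,\al}$-domain} if, in a neighborhood of each boundary point and after a rigid motion, $\Og$ coincides with $\{(x,y):y\le g(x)\}$ for a function $g$ satisfying a H\"older condition of order $\al$.
\end{defn}

\begin{proof}[Proof of Theorem \ref{thm-main}]
Every point of $\Og$ has a relative neighborhood contained in a set $T(G)$, where $T$ is an invertible affine map, $G$ is as in Section 3, and $T(G_*)\subset\Og$. At an interior point we take a constant $g$. At a boundary point we take a narrow box around it, rescale the horizontal and vertical variables so that $2\le g\le4$ on $[-2,2]^{d-1}$, and extend $g$ to $\RR^{d-1}$ by composing it with the nearest point projection onto this cube. By compactness, finitely many sets $T_i(G^{(i)})$ cover $\Og$.

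Choose $k\ge2$ with $2/k\le p_0$. Partition each $T_i(G^{(i)})$ by Theorem \ref{thm-special}, with $c\va$ in place of $\va$. From each cell remove the points of the preceding sets $T_{i'}(G^{(i')})$, $i'<i$. This increases neither measures nor oscillations. If $c=c(\Og,p_0)$ is small enough, the resulting partition of $\Og$ satisfies \eqref{main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-main}]
Let $f_0$ equal $f(\xi_j)$ on $\Og_j$. Then \eqref{main} gives $\|f-f_0\|_{L^p(\Og)}\le\va\|f\|_{L^p(\Og)}$. For $p\ge1$ use the triangle inequality, and for $p<1$ the subadditivity of $\|\cdot\|_{L^p}^p$. To obtain \eqref{MZ}, choose $\va$ depending on $p$.
\end{proof}

\begin{rem}\label{rem-holder}
For any $0<\al\le1$, Theorem \ref{thm-layer} holds with $\gamma=0$, by Proposition \ref{prop-cover}(ii). The proof in Section 4 works with any $\eta\in(0,1)$, and the bound in \eqref{count} becomes $C(n/\va)^dt^{-(7kd+4)\eta}$. Hence on every H\"older domain \eqref{main} holds with $N\le C_\sigma(n/\va)^dn^\sigma$, for every $\sigma>0$.
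\end{rem}

\section{Sharpness of the Marcinkiewicz type inequalities}

We first consider the number of cells in Theorem \ref{thm-main}. Let $T_m$ be the Chebyshev polynomial of degree $m$. Suppose that $\xi,\xi'\in\Og$ and $\xi'-\xi=se$ with $|e|=1$, $s>0$. Put $R=2\diam\Og$, and let $m$ be the largest odd integer not exceeding $\min\{n,R/s\}$. The polynomial $f(\zeta)=T_m(e\cdot(\zeta-\xi)/R)$ is bounded by $1$ on $\Og$, and
\[
|f(\xi')-f(\xi)|=\sin\bigl(m\arcsin(s/R)\bigr)\ge c\min\{1,ns\}.
\]
So for small $\va$, \eqref{main} with $p=\infty$ forces $\diam\Og_j\le C\va/n$, and hence $N\ge c(n/\va)^d$.

We now turn to the necessity of a regularity assumption. In the proof below, constants depend only on $d$ and $p$.

\begin{proof}[Proof of Theorem \ref{thm-neg}]
We take $g=1+\sum_{k\ge2}2^{-k}\varphi_k$, where $\varphi_k$ is continuous, $0\le\varphi_k\le1$, and $\varphi_k$ is supported inside $I_k=[2^{-k},2^{1-k}]$. Any such $g$ is continuous.

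Fix $k$, put $\Lambda=8^k$ and $\theta=4^{-\Lambda(p+1)}$, and let $m=m_k$ be a large integer. Let $Z$ be the set of zeros of $T_m$ in the middle half of $I_k$. Then $\#Z\sim2^{-k}m$, and the points of $Z$ are at least $2/m$ apart. For $z\in Z$ and $1\le l\le\Lambda$ put
\[
U_{z,l}=z+m^{-1}\bigl[4^{-l},\,4^{-l}+\theta4^{lp}\bigr],
\]
and let $U'_{z,l}$ be the concentric interval of twice the length. Since $\theta4^{lp}\le4^{-l}$, the intervals $U_{z,l}$ are disjoint, and $|T_m|\sim4^{-l}$ on $U'_{z,l}$. Choose $\varphi_k$ equal to $1$ on $\bigcup U_{z,l}$ and to $0$ outside $\bigcup U'_{z,l}$.

Take a family of $\sim2^{-k}m^{d-1}$ disjoint cubes $Q$ of side $1/m$ in
\[
[-1,1]^{d-2}\times\bigl[1+2^{-k-2},\,1+3\cdot2^{-k-2}\bigr].
\]
The number of pairs $i=(z,Q)$ is $P\sim4^{-k}m^d$. For each pair let $\zeta_i=(z,\text{center of }Q)$, and put
\[
A_{i,l}=U_{z,l}\times Q\subset\Og,\qquad f_i(\xi)=T_m(\xi_1)V_{\zeta_i}(\xi).
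\]
Here $V_{\zeta_i}$ is the kernel from \eqref{jackson} with $n=m$ and $bp\ge d+1$. Thus $f_i\in\Pi^d_{n_k}$ with $n_k=2m$. The sets $A_{i,l}$ are disjoint, $|A_{i,l}|=\theta4^{lp}m^{-d}$, and $|f_i|\ge c4^{-l}$ on $A_{i,l}$.

If $\xi\in\Og$ and $|\xi-\zeta_i|<2^{-k-2}$, then $\xi_1\in I_k$ and $\xi_d>1$, so $\xi_1\in\bigcup U'_{z',l}$. We have $\int_{U'_{z',l}}|T_m|^p\le C\theta/m$ for all $z'$ and $l$. Hence \eqref{jackson} gives
\begin{equation}\label{fi}
\int_\Og|f_i|^p\le\frac{C\Lambda\theta}{m^d}\sum_{z'\in Z}(1+m|z-z'|)^{-2}+\frac{C2^k}{m^{d+1}}\le\frac{C\Lambda\theta}{m^d},
\end{equation}
provided that $m$ is large enough in terms of $k$.

Now let $\{\Og_j\}_{j=1}^N$ be a partition as in the theorem, and put $w_{j,i,l}=|\Og_j\cap A_{i,l}|/|A_{i,l}|$. These numbers lie in $[0,1]$ and add up to $P\Lambda$. For each $j$,
\[
|\Og_j|\ge\frac\theta{m^d}\sum_{i,l}w_{j,i,l}4^{lp},\qquad\sum_i\sup_{\Og_j}|f_i|^p\ge c\sum_{(i,l):\,w_{j,i,l}>0}4^{-lp}.
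\]
The second inequality holds because a sum of distinct terms of a geometric sequence is at most a constant times its largest term. Using the Cauchy--Schwarz inequality twice, and $\sqrt w\ge w$ on $[0,1]$, we get
\[
\sum_i\sum_j|\Og_j|\sup_{\Og_j}|f_i|^p\ge\frac{c\theta}{m^d}\sum_j\Bigl(\sum_{i,l}w_{j,i,l}\Bigr)^2\ge\frac{c\theta}{m^d}\cdot\frac{(P\Lambda)^2}N .
\]
By the hypothesis and \eqref{fi}, the left-hand side is at most $CC_0P\Lambda\theta m^{-d}$. Therefore $N\ge cP\Lambda/C_0\ge c\,2^kn_k^d/C_0$.
\end{proof}

\section{Optimal meshes on arbitrary compact sets}

In this section we prove Theorem \ref{thm-mesh}. Let $\mathcal X_m$ be the space of restrictions to $\Og$ of the polynomials of degree at most $m$. If $\Og\subset\RR^d$ we use real polynomials; the complex case then follows by considering $\re(e^{i\theta}f)$. When $L^2(\nu)$ defines a norm on $\mathcal X_m$, put
\[
K_m^\nu(z)=\max_{0\ne F\in\mathcal X_m}\frac{|F(z)|^2}{\|F\|_{L^2(\nu)}^2},\qquad z\in\Og .
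\]

Bos and Vianello \cite{BV} observed that a bound $K^\nu_{2n}\le CK^\nu_n$ leads to optimal meshes, and this is the approach used for convex bodies in \cite{DP2}. We show that a measure with this property always exists, if it is allowed to depend on $n$. The proof combines a variant of the determinant maximization of Kiefer and Wolfowitz \cite{KW} with the monic extremal polynomials of Zaharjuta \cite{Za}.

\begin{lem}\label{lem-doubling}
For every nonempty compact $\Og\subset\CC^d$ and $n\in\NN$ there is a finite positive measure $\nu$ on $\Og$ such that $L^2(\nu)$ defines a norm on $\mathcal X_{2n}$ and
\[
K_{2n}^\nu(z)\le(2^d+1)K_n^\nu(z),\qquad z\in\Og .
\]
\end{lem}

\begin{proof}
After a dilation, $\Og$ lies in the unit polydisc. Order the monomials by degree, and lexicographically within each degree. Let $\mathcal B_m$ be the set of exponents $\mathbf a$ with $|\mathbf a|\le m$ for which $z^{\mathbf a}|_\Og$ is not a linear combination of earlier monomials. The corresponding monomials form a basis of $\mathcal X_m$. Let $t_{\mathbf a}(\nu)$ be the squared distance in $L^2(\nu)$ from $z^{\mathbf a}$ to the span of the earlier monomials. Then the Gram determinant of this basis is
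\[
\mathcal G_m(\nu)=\prod_{\mathbf a\in\mathcal B_m}t_{\mathbf a}(\nu).
\]
Multiplication by a monomial preserves the order and does not increase absolute values on $\Og$. So if $\mathbf a\in\mathcal B_{2n}$ and $\mathbf a'=(\lfloor a_1/2\rfloor,\dots,\lfloor a_d/2\rfloor)$, then $\mathbf a'\in\mathcal B_n$ and $t_{\mathbf a}(\nu)\le t_{\mathbf a'}(\nu)$.

Choose a finitely supported measure $\nu_0$ on $\Og$ that defines a norm on $\mathcal X_{2n}$, and multiply it by a constant so that $t_{\mathbf a}(\nu_0)\ge1$ for all $\mathbf a\in\mathcal B_{2n}$. If $\nu\ge\nu_0$, then all these $t_{\mathbf a}(\nu)$ are at least $1$. The map $\mathbf a\mapsto\mathbf a'$ is at most $2^d$-to-one, so $\mathcal G_{2n}(\nu)\le\mathcal G_n(\nu)^{2^d}$. Hence
\[
\Psi(\nu):=\frac{\mathcal G_{2n}(\nu)}{\mathcal G_n(\nu)^{2^d+1}}\le\frac1{\mathcal G_n(\nu)}\le\frac1{t_{\mathbf 0}(\nu)}=\frac1{\nu(\Og)} .
\]
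Thus a maximizing sequence for $\Psi$ on $\{\nu:\nu\ge\nu_0\}$ has bounded mass. By weak-$*$ compactness and continuity, the maximum is attained at some $\nu$.

For $z\in\Og$, $s\ge0$ and $m\le2n$ we have $\mathcal G_m(\nu+s\delta_z)=\mathcal G_m(\nu)(1+sK_m^\nu(z))$. So maximality gives
\[
1+sK_{2n}^\nu(z)\le\bigl(1+sK_n^\nu(z)\bigr)^{2^d+1},\qquad s\ge0 .
\]
Letting $s\to0$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-mesh}]
Take $\nu$ from Lemma \ref{lem-doubling}. Form a system $\Phi$ of degree $2n$ from polynomials whose restrictions are an orthonormal basis of $\mathcal X_{2n}$ in $L^2(\nu)$, together with a basis of the polynomials of degree at most $2n$ that vanish on $\Og$. The latter do not contribute at points of $\Og$. So \eqref{vanish} holds for $z,z'\in\Og$ and $F\in\mathcal X_{2n}$, with $K=K_{2n}^\nu$ and the norm of $L^2(\nu)$.

Let $f\in\mathcal X_n$ and $z,z'\in\Og$. Choose $Q\in\mathcal X_n$ with $Q(z)=1$ and $\|Q\|_{L^2(\nu)}^2=1/K_n^\nu(z)$. Applying \eqref{vanish} to $F=(f-f(z'))Q$, we obtain
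\[
|f(z)-f(z')|\le2\varrho(z,z')\Bigl(\frac{K_{2n}^\nu(z)}{K_n^\nu(z)}\Bigr)^{1/2}\|f\|_{C(\Og)}\le2\sqrt{2^d+1}\,\varrho(z,z')\|f\|_{C(\Og)}.
\]
Take a maximal $\rho$-separated subset of $\Og$ with $\rho=\va/(4\sqrt{2^d+1})$, and assign each point of $\Og$ to the first point of this subset within $\varrho$-distance $\rho$. The resulting cells have $\varrho$-diameter at most $2\rho$, so the oscillation of $f$ on each of them is at most $\va\|f\|_{C(\Og)}$. Their number is bounded by Proposition \ref{prop-cover}(i), and by Proposition \ref{prop-cover}(ii) if $\Og\subset\RR^d$.
\end{proof}

One case is left open by Theorems \ref{thm-main} and \ref{thm-neg}. For $p<\infty$ and $C^{0,\al}$-domains with $0<\al\le\al_d$, we have only the bound $N\le C_\sigma n^{d+\sigma}$ of Remark \ref{rem-holder}. Does \eqref{MZ} hold with $N\le Cn^d$ on every H\"older domain?

\end{document}
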